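# The copy complexity of detecting entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many copies of an unknown mixed state on $(\mathbb C^N)^{\otimes D}$ are needed to decide whether it is separable or $\varepsilon$-far from separable in trace distance. For every fixed $D\ge2$ the answer is $\min\{N^{D+1}/\varepsilon^4,\ N^{2D}/\varepsilon^2\}$. For two parties and small constant $\varepsilon$ this is $\Theta(N^3)$; the previous bounds were $\Omega(N^2)$ and $O(N^4)$. If each copy is measured in fresh random local bases, the optimal number of copies is larger by a factor $\Theta(N^D)$.

## 1. Introduction

Collins, Gurau and Lionni [CGL] proposed to detect entanglement in large multipartite systems through randomized local measurements, whose moments are generated by the tensor Harish-Chandra–Itzykson–Zuber (HCIZ) integral. Their criterion assumes a scaling ansatz for the trace invariants of the state, and does not say how many measurements an experiment needs. We determine that number, with no assumption on the state.

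Fix $D\ge 2$. Put $\mathcal H=(\mathbb C^N)^{\otimes D}$ and $d=N^D$. Let $\mathrm{Sep}$ be the convex hull of the pure product states. A state $\rho$ is *$\varepsilon$-far* from a set if $\frac12\|\rho-\sigma\|_1\ge\varepsilon$ for all $\sigma$ in that set. A *test* measures $\rho^{\otimes n}$. With probability at least $2/3$, it must accept if $\rho\in\mathrm{Sep}$ and reject if $\rho$ is $\varepsilon$-far from $\mathrm{Sep}$.

Let $n_{\rm all}(N,\varepsilon)$ be the least $n$ for which a test exists. Let $n_{\rm loc}(N,\varepsilon)$ be the least $n$ when each party measures each copy in an independent Haar-random basis, and the bases and outcomes are then processed arbitrarily.

### Previous results

The problem of determining $n_{\rm all}$ for $D=2$ appears in the survey of Montanaro and de Wolf [MW], who proved the lower bound $\Omega(N^2)$ for constant $\varepsilon$. Bădescu and O'Donnell [BO] proved $\Omega(N^2/\varepsilon^2)$ for $\varepsilon=\Omega(N^{-1/2})$. The best upper bound was full tomography, $O(N^4/\varepsilon^2)$ [OW]; see also [HHJWY].

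Bădescu and O'Donnell call it the "ultimate goal" to determine $n_{\rm all}$ up to constant factors as a function of $N$ and $\varepsilon$. They mention $\widetilde\Theta(N^3)$ as a possibility for constant $\varepsilon$. In a different model, Aubrun and Szarek [AS] showed that $\exp(cN^3/\log N)$ positive maps are needed to detect all robustly entangled states.

Recent work gives complete families of invariant witnesses [FBRHF], finite-sample guarantees for a third-order randomized criterion [SMPS], and faster algorithms when the density matrix is given [JWX]. To my knowledge, the bounds on $n_{\rm all}$ above had not been improved.

### New results

Define
$$Q(N,\varepsilon)=\min\Big\{\frac{N^{D+1}}{\varepsilon^4},\ \frac{N^{2D}}{\varepsilon^2}\Big\}.$$

**Theorem 1.** For each $D\ge2$ there are $c,C,\varepsilon_0>0$ such that, for all $N\ge2$ and $0<\varepsilon\le\varepsilon_0$,
$$c\,Q(N,\varepsilon)\le n_{\rm all}(N,\varepsilon)\le C\,Q(N,\varepsilon).$$

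**Theorem 2.** In the same range,
$$c\,N^DQ(N,\varepsilon)\le n_{\rm loc}(N,\varepsilon)\le C\,N^DQ(N,\varepsilon).$$

Thus, at constant accuracy, detecting entanglement is cheaper than tomography by a factor $N^{D-1}$. For $\varepsilon\le N^{-(D-1)/2}$, tomography is optimal.

The upper bound in Theorem 1 comes from a general statement.

**Theorem 3.** Let $\mathcal C_0$ be a compact convex set of states on $\mathbb C^d$, contained in the convex hull of $K\ge2$ states. Then $O(d\log K/\varepsilon^4)$ copies suffice to test whether $\rho\in\mathcal C_0$ or $\rho$ is $\varepsilon$-far from $\mathcal C_0$. The implied constant is absolute.

These results count copies; the tests are not claimed to be computationally efficient. The lower bound in Theorem 2 concerns the stated protocol. Whether it holds for all single-copy strategies is left open.

### Methods and credit

For Theorem 3 we learn the state in a $\chi^2$-divergence and then certify the estimate, following the classical scheme of [ADK]. Our main observation is that this learning problem reduces to guessing *one* vertex in a convex decomposition of the state.

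To analyse the guess, we pass to a Bayesian problem and choose a number of copies at which one more copy gives little information. This idea is taken from Chen, O'Donnell, Pelecanos and Wright [COPW, Appendix A]. Inequality (5) below is a recoverability bound of the type in [FR, SBT], and the measurement is the variant of the pretty good measurement used in [BT].

For the lower bounds, we compare a random mixture of product states with a second mixture that carries entangling noise. The weights have matching moments, as in classical lower bounds [LNS, BCG]. We exchange the terms one at a time, by Lindeberg's method. Each exchange is controlled by the high-order coefficients of the rank-one bipartite tensor HCIZ integral
$$\int e^{t\operatorname{tr}(PUPU^*)}\,dU=\sum_{k\ge0}\frac{t^k}{k!}\binom{L+k-1}{k}^{-2}.$$
Here $P$ is a pure product state on $\mathbb C^L\otimes\mathbb C^L$ and $U$ is a local unitary. The high-order terms stay negligible for $t$ up to a constant multiple of $L$. This is the source of the extra factor $N$ in $N^{D+1}$.

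## 2. Preliminaries

We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ for the trace, Hilbert–Schmidt and operator norms. Constants $c,C$ depend only on $D$ and may change from line to line. For $S\subseteq\{1,\dots,D\}$, $Y_S$ is the partial trace of $Y$ over the parties outside $S$.

We use the following known results.

**(F1) Tomography** [OW]. With $O(d^2/\varepsilon^2)$ copies one can estimate a state on $\mathbb C^d$ to trace distance $\varepsilon$, with probability $0.9$.

**(F2) Certification** [BOW, Theorem 1.3]. Let $\omega\ge I/(2d)$ be a known state with eigenvalues $\omega_a$. In its eigenbasis, put
$$\chi_B^2(\rho\|\omega)=\sum_{a,b}\frac{2|(\rho-\omega)_{ab}|^2}{\omega_a+\omega_b}.$$
Then $O(d/\varepsilon^2)$ copies distinguish $\chi_B^2\le\varepsilon^2/2$ from $\chi_B^2\ge\varepsilon^2$, with probability $0.9$.

**(F3) Trace inequalities.** For a state $\tau$ and Hermitian $H$, the Gibbs variational principle gives $\operatorname{tr}\tau(H-\log\tau)\le\log\operatorname{tr}e^H$. For positive definite $A,B,G$, Lieb's inequality [L] gives
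$$\operatorname{tr}e^{\log A-\log B+\log G}\le\int_0^\infty\operatorname{tr}\big[A(s+B)^{-1}G(s+B)^{-1}\big]\,ds.$$

**(F4) Matrix Chernoff bound** [T]. Let $0\le Y_i\le I$ be independent $L\times L$ matrices with $\sum_i\mathbb EY_i\le\mu I$. Then $\mathbb P(\|\sum_iY_i\|\ge3\mu)\le Le^{-\mu}$.

We also use that, for a uniform unit vector $v\in\mathbb C^N$, $\mathbb E(vv^*)^{\otimes k}$ is the projector onto the symmetric subspace divided by its dimension $\binom{N+k-1}k$.

### Randomized local measurements

In the local protocol, it suffices to record the observed product vector $v=v_1\otimes\dots\otimes v_D$. Given $v$, the rest of the data has a law independent of $\rho$. With respect to the product of the uniform measures, $v$ has density $g_\rho$, where
$$g_Y(v)=d\,\langle v,Yv\rangle .$$
The second-moment formula gives, for Hermitian $Y,Y'$,
$$\int g_Yg_{Y'}=\Big(\frac N{N+1}\Big)^D\sum_{S\subseteq\{1,\dots,D\}}\operatorname{tr}(Y_SY'_S).\tag{1}$$

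### A polytope containing the depolarized separable states

Define channels
$$\Delta(Y)=\frac D{D+1}Y+\frac{\operatorname{tr}Y}{D+1}\frac IN\quad\text{on }\mathbb C^N,\qquad\Lambda=\Delta^{\otimes D}.$$
Polytope approximations like the following one appear in [AS].

**Lemma 4.** There is a set $\mathcal V$ of at most $e^{CN}$ pure product states with $\Lambda(\mathrm{Sep})\subseteq\operatorname{conv}\mathcal V$. Moreover, for Hermitian $Y$,
$$\|Y\|_1\le e^2\|\Lambda Y\|_1,\qquad\|\Lambda Y\|_2\le\|Y\|_2\le e\|\Lambda Y\|_2 .$$

*Proof.* Let $Z=\{y\in\mathbb Z[i]^N:0<\|y\|^2\le4DN\}$. Then $|Z|\le\sum_{y\in\mathbb Z[i]^N}e^{4DN-\|y\|^2}\le e^{CN}$.

Given a unit vector $x$, round the real and imaginary parts of the coordinates of $\sqrt{DN}\,x$ to adjacent integers, independently and without bias. The result $y$ has norm at most $\sqrt{DN}+\sqrt{2N}$, so it lies in $Z\cup\{0\}$. The matrix $\mathbb Eyy^*-DNxx^*$ is diagonal, with entries in $[0,\frac12]$.

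Since $Z$ contains the standard basis, $DNxx^*+I=(D+1)N\Delta(xx^*)$ is a nonnegative combination of the matrices $yy^*$, $y\in Z$. Normalizing and taking tensor products gives $\mathcal V$.

We have $\Delta^{-1}(Y)=(1+\frac1D)Y-\frac1D\operatorname{tr}(Y)\frac IN$. Applied to one party, this map increases the trace norm by a factor of at most $1+2/D$. Finally, $\Delta$ is self-adjoint for the Hilbert–Schmidt inner product, with eigenvalues $1$ and $D/(D+1)$. ∎

## 3. The upper bound for arbitrary measurements

For a positive definite state $\omega$, define an inner product on Hermitian matrices by
$$\langle Y,Y'\rangle_\omega=\operatorname{tr}(Y\omega^{-1/2}Y'\omega^{-1/2}).$$
For every state $\rho$,
$$\|\rho-\omega\|_1^2\le\chi_B^2(\rho\|\omega)\le\|\rho-\omega\|_\omega^2=\|\rho\|_\omega^2-1.\tag{2}$$
The first inequality is Cauchy–Schwarz against the sign of $\rho-\omega$. The second is the arithmetic–geometric mean inequality. Since $x\mapsto x^{-1/2}$ is operator decreasing,
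$$\omega'\ge\omega/2\quad\Longrightarrow\quad\|Y\|_{\omega'}^2\le2\|Y\|_\omega^2.\tag{3}$$

In the next two statements, $\mathcal C$ is a compact convex set of states on $\mathbb C^d$. We assume that all its elements are at least $I/(2d)$, and that it lies in the convex hull of states $P_1,\dots,P_K$, with $K\ge2$.

**Lemma 5.** Let $\omega\in\mathcal C$, $0<u\le1$ and $n\ge1$. There is a measurement on $n$ copies, with finitely many outcomes $\hat\rho\in\mathcal C$, such that every $\rho\in\mathcal C$ satisfies
$$\mathbb E\|\rho-\hat\rho\|_\omega^2\le u\|\rho\|_\omega^2+\frac{9d\log K}{un}.\tag{4}$$

*Proof.* First let $\rho$ be drawn from a known finite prior: $\rho=\rho_j\in\mathcal C$ with probability $\nu_j$. Write $\rho_j=\sum_x\mu_j(x)P_x$ for probability vectors $\mu_j$, and set
$$A_{x,t}=\sum_j\nu_j\mu_j(x)\rho_j^{\otimes t},\qquad B_t=\sum_xA_{x,t}=\sum_j\nu_j\rho_j^{\otimes t}.$$
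After discarding indices $x$ of total weight zero, all these matrices are positive definite.

*Choosing the number of copies.* The conditional entropy of $x$ given $t$ copies is
$$h_t=\sum_x\operatorname{tr}A_{x,t}(\log B_t-\log A_{x,t}).$$
We have $h_0\le\log K$. Also $h_t\ge0$, by operator monotonicity of the logarithm. Hence some $t\in\{0,\dots,n-1\}$ satisfies $h_t-h_{t+1}\le(\log K)/n$.

*The measurement.* Measure $t$ copies with the effects
$$M_j=\nu_j\int_0^\infty(s+B_t)^{-1}\rho_j^{\otimes t}(s+B_t)^{-1}\,ds,$$
and output $\hat\rho=\rho_j$ on outcome $j$. Since $\int_0^\infty B_t(s+B_t)^{-2}ds=I$, we have $\sum_jM_j=I$ and $\operatorname{tr}(B_tM_j)=\nu_j$. In particular, $\hat\rho$ has the same distribution as $\rho$.

Draw $x$ from the chosen decomposition of $\rho$, and $\hat x$ from that of $\hat\rho$. We claim that for any Hermitian $O_1,\dots,O_K$,
$$\mathbb E\operatorname{tr}(\rho O_x)\le\frac{\log K}n+\log\mathbb E\operatorname{tr}(\rho\,e^{O_{\hat x}}).\tag{5}$$
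Apply the Gibbs principle to
$$\tau=\bigoplus_xA_{x,t+1},\qquad H=\bigoplus_x\Big[\log B_{t+1}-\log(B_t\otimes I)+\log(A_{x,t}\otimes e^{O_x})\Big].$$
Tracing out the last copy of $A_{x,t+1}$ gives $A_{x,t}$, so
$$\operatorname{tr}\tau(H-\log\tau)=\mathbb E\operatorname{tr}(\rho O_x)-(h_t-h_{t+1}).$$
Lieb's inequality, applied in each block, gives
$$\operatorname{tr}e^H\le\sum_{j,x}\mu_j(x)\operatorname{tr}\big[B_{t+1}(M_j\otimes e^{O_x})\big]=\mathbb E\operatorname{tr}(\rho\,e^{O_{\hat x}}).$$
This proves (5).

*From one vertex to the whole state.* Take $O_x=\theta\,\omega^{-1/2}P_x\omega^{-1/2}$ with $\theta=u/(4d)$. Then $0\le O_x\le\frac u2I$, so $e^{O_x}\le I+(1+\frac u2)O_x$. Inequality (5) yields
$$\theta\,\mathbb E\|\rho\|_\omega^2\le\frac{\log K}n+\Big(1+\frac u2\Big)\theta\,\mathbb E\langle\rho,\hat\rho\rangle_\omega .$$
Because $\rho$ and $\hat\rho$ have the same distribution, $\mathbb E\langle\rho,\hat\rho\rangle_\omega\le\mathbb E\|\rho\|_\omega^2$ and
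$$\mathbb E\|\rho-\hat\rho\|_\omega^2=2\,\mathbb E\|\rho\|_\omega^2-2\,\mathbb E\langle\rho,\hat\rho\rangle_\omega\le u\,\mathbb E\|\rho\|_\omega^2+\frac{8d\log K}{un}.$$

*Removing the prior.* Let $\mathcal N\subset\mathcal C$ be a finite net. The $n$-copy measurements with outcomes in $\mathcal N$ form a compact convex set. The expectation of $\|\rho-\hat\rho\|_\omega^2-u\|\rho\|_\omega^2$ is affine in the measurement and in the prior on $\mathcal N$. By the minimax theorem, a single measurement satisfies (4), with $8$ in place of $9$, for all $\rho\in\mathcal N$.

This expectation is Lipschitz in $\rho$, uniformly over the measurement and the net. A sufficiently fine net therefore gives (4) on all of $\mathcal C$. ∎

We now apply the lemma repeatedly, improving the reference state $\omega$ each time.

**Proposition 6.** For $0<\alpha\le1$, there is a procedure that uses $O(d\log K/\alpha^2)$ copies and always outputs some $\omega\in\mathcal C$. If $\rho\in\mathcal C$, then $\mathbb E\|\rho-\omega\|_\omega^2\le\alpha$.

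*Proof.* Suppose the current, possibly random, $\omega\in\mathcal C$ satisfies $\mathbb E\|\rho-\omega\|_\omega^2\le b$ for a known number $b\le2d$. Initially any $\omega\in\mathcal C$ works, with $b=2d$.

Apply Lemma 5 to fresh copies, with
$$u=\frac{\min\{1,b\}}{48},\qquad n=\Big\lceil\frac{216\,d\log K}{ub}\Big\rceil .$$
By (2) and (4), $\mathbb E\|\rho-\hat\rho\|_\omega^2\le u(1+b)+b/24\le b/12$.

Put $\omega'=(\omega+\hat\rho)/2\in\mathcal C$. By (3),
$$\|\rho-\omega'\|_{\omega'}^2\le\tfrac12\|(\rho-\omega)+(\rho-\hat\rho)\|_\omega^2\le\tfrac34\|\rho-\omega\|_\omega^2+\tfrac32\|\rho-\hat\rho\|_\omega^2 .$$
The expectation of the right side is at most $7b/8$.

Replace $(\omega,b)$ by $(\omega',7b/8)$, and repeat until $b\le\alpha$. A step costs $O(d\log K\,(b^{-1}+b^{-2}))$ copies. Summing the geometric series gives $O(d\log K/\alpha^2)$. ∎

**Proof of Theorem 3.** Apply the channel $\rho\mapsto\rho'=\frac12(\rho+I/d)$ to every copy. The image $\mathcal C$ of $\mathcal C_0$ satisfies the assumptions above. Run Proposition 6 with $\alpha=\varepsilon^2/20$. Then compare fresh copies of $\rho'$ with the output $\omega$, using (F2).

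If $\rho\in\mathcal C_0$, then (2) and Markov's inequality give $\chi_B^2(\rho'\|\omega)\le\varepsilon^2/2$ with probability at least $0.9$. If $\rho$ is $\varepsilon$-far from $\mathcal C_0$, then $\chi_B^2(\rho'\|\omega)\ge\|\rho'-\omega\|_1^2\ge\varepsilon^2$ for every $\omega\in\mathcal C$. In both cases the answer is correct with probability at least $0.8$. ∎

**Proof of the upper bound in Theorem 1.** Apply $\Lambda$ to every copy. By Lemma 4, if $\rho$ is $\varepsilon$-far from $\mathrm{Sep}$, then $\Lambda\rho$ is $e^{-2}\varepsilon$-far from $\Lambda(\mathrm{Sep})$. Theorem 3, with $\log K\le CN$, gives a test with $CdN/\varepsilon^4$ copies. The bound $Cd^2/\varepsilon^2$ follows from (F1). ∎

## 4. The upper bound for randomized local measurements

We use classical shadows and median-of-means estimation [HKP]. To an outcome $v$, associate the matrix
$$T(v)=\bigotimes_{c=1}^D\big((N+1)v_cv_c^*-I\big).$$
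The second-moment formula gives $\mathbb E_\rho T=\rho$.

**Lemma 7.** For every state $\rho$ and Hermitian $B$, $\ \mathbb E_\rho(\operatorname{tr}BT)^2\le C\|B\|_2^2$.

*Proof.* Put $f(v)=\operatorname{tr}BT(v)$. All $L^p$ norms refer to the uniform measure.

For one party, the map $B\mapsto f$ sends $I$ to the constant $1$. It sends a traceless $B$ to a mean-zero function of squared $L^2$ norm $\frac{N+1}N\|B\|_2^2$. Taking tensor products gives $\|f\|_{L^2}^2\le(3/2)^D\|B\|_2^2$.

As a function of one $v_c$, $f$ is a constant plus $\langle v_c,B_0v_c\rangle$, with $B_0$ traceless and Hermitian. Moreover,
$$\int\langle v_c,B_0v_c\rangle^4=\frac{3(\operatorname{tr}B_0^2)^2+6\operatorname{tr}B_0^4}{N(N+1)(N+2)(N+3)}\le9\Big(\int\langle v_c,B_0v_c\rangle^2\Big)^2 .$$
So in each variable the $L^4$ norm is at most twice the $L^2$ norm. Minkowski's integral inequality then gives $\|f\|_{L^4}\le2^D\|f\|_{L^2}$.

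By (1), $\|g_\rho\|_{L^2}^2\le2^D$. The claim follows from $\mathbb E_\rho f^2\le\|g_\rho\|_{L^2}\|f\|_{L^4}^2$. ∎

Thus the covariance of $T$, on the $d^2$-dimensional space of Hermitian matrices, has norm at most $C$.

**Proof of the upper bound in Theorem 2.** The average $\bar T$ of $n$ samples satisfies $\mathbb E\|\bar T-\rho\|_1^2\le d\,\mathbb E\|\bar T-\rho\|_2^2\le Cd^3/n$. This gives the bound $Cd^3/\varepsilon^2$. It remains to give a test with $Cd^2N/\varepsilon^4$ copies.

*Stage 1.* Put $\alpha=\varepsilon^2/(4e^2d)$. For $P\in\mathcal V$ we have $\|\Lambda P\|_2\le1$. By Lemma 7 and median-of-means, $CN/\alpha^2$ samples estimate all the numbers $\operatorname{tr}(\rho\,\Lambda P)$, $P\in\mathcal V$, to within $\alpha$, with probability $0.9$. Choose $\sigma\in\mathrm{Sep}$ that matches all the estimates to within $\alpha$. Reject if there is none.

Suppose $\rho$ is separable and the estimates are accurate. Then $\sigma$ exists, and $Y=\Lambda(\rho-\sigma)$ satisfies $|\operatorname{tr}YP|\le2\alpha$ for all $P\in\mathcal V$. Both $\Lambda\rho$ and $\Lambda\sigma$ lie in $\operatorname{conv}\mathcal V$, so
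$$\|Y\|_2^2=\operatorname{tr}(Y\Lambda\rho)-\operatorname{tr}(Y\Lambda\sigma)\le4\alpha .$$
Hence $\mu:=\|\rho-\sigma\|_2^2\le\varepsilon^2/d$. If instead $\rho$ is $\varepsilon$-far from $\mathrm{Sep}$, then $\mu\ge4\varepsilon^2/d$ for every choice of $\sigma$.

*Stage 2.* Take two fresh averages $\bar T_1,\bar T_2$, of $n'$ samples each. The statistic $\operatorname{tr}[(\bar T_1-\sigma)(\bar T_2-\sigma)]$ has mean $\mu$ and variance at most $C(\mu/n'+d^2/n'^2)$. Accept if it is at most $2\varepsilon^2/d$. When $n'$ is a large enough multiple of $d^2/\varepsilon^2$, Chebyshev's inequality shows that this separates the two cases with probability $0.9$. ∎

## 5. The lower bounds

One construction proves both lower bounds.

### 5.1 A boundary state with many witnesses

Put $L=\lfloor N/2\rfloor$ and $\mathcal G=(\mathbb C^L)^{\otimes D}$. Let $\pi$ be the maximally mixed state on $\mathcal G$.

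For parties 1 and 2, embed $\mathbb C^2\otimes\mathbb C^L$ in $\mathbb C^N$. For the other parties, embed $\mathbb C^L$ in $\mathbb C^N$. This identifies $(\mathbb C^2\otimes\mathbb C^2)\otimes\mathcal G$ with a product subspace of $\mathcal H$. Operators on this subspace are extended by zero.

Let $\Phi=\phi\phi^*$, where $\phi=|00\rangle+|11\rangle$. Define
$$\Omega=\frac{I_{\mathcal H}+\Phi\otimes I_{\mathcal G}}{d+2L^D},\qquad\iota(Y)=|01\rangle\langle01|\otimes Y .$$

The state $\Omega$ is separable. Indeed, $I_4+\Phi=6\,\mathbb E(yy^*\otimes\bar y\bar y^*)$ for a uniform unit vector $y\in\mathbb C^2$. Also, the projector onto the complement of a product subspace is a sum of product projectors. Since $2L^D\le d/2$, we have $\Omega\ge\frac2{3d}I$. The map $\iota$ is induced by local isometries, so it preserves separability.

For $W$ on $\mathcal G$, let $\|W\|_\times=\sup|\langle u,Wu'\rangle|$, the supremum being over unit product vectors $u,u'$.

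**Lemma 8.** Let $W$ be Hermitian with $\|W\|_\times\le\beta$, and put $\mathcal W=(I_4-\Phi)\otimes(2\beta I-W)$. Then $\operatorname{tr}\mathcal W\sigma\ge0$ for all $\sigma\in\mathrm{Sep}$. Moreover,
$$\operatorname{tr}\mathcal W\Omega=0,\qquad\operatorname{tr}\mathcal W\iota(Y)=\operatorname{tr}(2\beta I-W)Y,\qquad\|\mathcal W\|\le2\beta+\|W\|.$$

*Proof.* The displayed claims follow from $\operatorname{tr}(I_4-\Phi)(I_4+\Phi)=0$, $\Phi|01\rangle=0$ and $\|I_4-\Phi\|=1$.

Let $\Gamma$ denote transposition of party 2. It preserves the set of pure product states and the norm $\|\cdot\|_\times$. So it suffices to show that $\mathcal W^\Gamma$ is nonnegative on product vectors.

We have $(I_4-\Phi)^\Gamma=zz^*$ with $z=|01\rangle-|10\rangle$. Consider a product vector whose first two factors are $\sum_a|a\rangle\otimes x_a$ and $\sum_b|b\rangle\otimes y_b$, and whose other factors have product $r$. On this vector, $\mathcal W^\Gamma$ takes the value
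$$2\beta\|\zeta\|^2-\langle\zeta,W^\Gamma\zeta\rangle,\qquad\zeta=(x_0\otimes y_1-x_1\otimes y_0)\otimes r .$$
By the Schmidt decomposition, $\zeta=s_1\zeta_1+s_2\zeta_2$ with unit product vectors $\zeta_i$, $s_i\ge0$ and $s_1^2+s_2^2=\|\zeta\|^2$. Hence $\langle\zeta,W^\Gamma\zeta\rangle\le(s_1+s_2)^2\beta\le2\beta\|\zeta\|^2$. ∎

We will use the following form of Cauchy–Schwarz. For Hermitian $F$ and a positive definite state $\Theta$,
$$\|F\|_1^2\le\operatorname{tr}(F\Theta^{-1}F).\tag{6}$$

*Bounded $N$.* Lemma 8, with $W=0$ and $\beta=\frac12$, shows that $\rho=(1-2\varepsilon)\Omega+\varepsilon\,\Phi\otimes\pi$ is $\varepsilon$-far from $\mathrm{Sep}$. By (6),
$$\|\rho^{\otimes n}-\Omega^{\otimes n}\|_1^2\le(\operatorname{tr}\rho\Omega^{-1}\rho)^n-1\le(1+12d\varepsilon^2)^n-1 .$$
So every test needs $n\ge c/(d\varepsilon^2)$. This proves both lower bounds for bounded $N$. From now on, $N$ is sufficiently large in terms of $D$, and $o(1)$ refers to $N\to\infty$, uniformly in $\varepsilon$.

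### 5.2 The effect of one random term

Let $P=P^1\otimes\dots\otimes P^D$ be a product of independent uniform pure states on $\mathbb C^L$. Write $P^c=I/L+(P^c-I/L)$ and expand $P$ into $2^D$ terms. These terms are Hilbert–Schmidt orthogonal. They are also orthogonal as random variables, entry by entry.

Let $X$ be the sum of the terms with at least two centred factors. Equivalently,
$$X=P+(D-1)\pi-\sum_{c=1}^DP^{[c]},\tag{7}$$
where $P^{[c]}$ has the factor $P^c$ on party $c$ and $I/L$ on the others. We have
$$(1-1/L)^D\le\|X\|_2^2\le1,\qquad X_S=0\ \text{ for }|S|\le1 .$$
In particular, $\operatorname{tr}X=0$ and $\|X\|\le1$.

For all subsets $S_1,\dots,S_k$,
$$\big\|\mathbb E[X_{S_1}\otimes\dots\otimes X_{S_k}]\big\|_2^2\le\binom{L+k-1}k^{-2}.\tag{8}$$
To prove this, we may assume that all $|S_j|\ge2$. Each $X_S$ is the image of $P_S$ under a fixed Hilbert–Schmidt orthogonal projection. So the left side is at most the same expression with $P$ in place of $X$, which equals $\mathbb E\prod_j\prod_{c\in S_j}q_c$. Here $q_c=\operatorname{tr}(P^cP'^c)$ for an independent copy $P'$. The $q_c$ are independent, and $\mathbb Eq_c^k=\binom{L+k-1}k^{-1}$. Hölder's inequality gives (8).

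Let $\mathcal D(\rho)$ denote the data available to the test, and define a number $A$, as follows.

- For arbitrary measurements, $\mathcal D(\rho)=\rho^{\otimes n}$ and $A=4d$.
- For the local protocol, $\mathcal D(\rho)=g_\rho^{\otimes n}$ and $A=2^{D+2}$. In this case $\|\cdot\|_1$, applied to data, is the $L^1$ norm.

**Lemma 9.** Let $\rho_0\ge I/(4d)$ be a state, and write $\mathbb E_X\mathcal D(\rho_0+z\,\iota(X))=\sum_kz^kF_k$. If $w>0$ and $Anw^2\le L/4$, then
$$w^k\|F_k\|_1\le2^{-k}\binom{L+k-1}k^{-1/2}.$$

*Proof.* We first show that
$$\|F_k\|_1^2\le\binom nkA^k\binom{L+k-1}k^{-2}.\tag{9}$$
The coefficient $F_k$ is a sum over the $k$-element sets of copies that carry $\iota(X)$.

For arbitrary measurements, apply (6) with $\Theta=\rho_0^{\otimes n}$. The cross terms between distinct sets vanish, because $\operatorname{tr}X=0$. Each diagonal term is at most $(4d)^k\|\mathbb EX^{\otimes k}\|_2^2$. Now (8) gives (9).

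For the local protocol, use $\|F_k\|_1^2\le\int F_k^2/g_{\rho_0}^{\otimes n}$. The cross terms vanish because $\int g_{\iota(X)}=0$. Let $X'$ be an independent copy of $X$. Since $g_{\rho_0}\ge\frac14$, identity (1) bounds each diagonal term by
$$4^k\,\mathbb E\Big(\int g_{\iota(X)}g_{\iota(X')}\Big)^k\le4^k\sum_{S_1,\dots,S_k}\big\|\mathbb E[X_{S_1}\otimes\dots\otimes X_{S_k}]\big\|_2^2 .$$
There are $2^{Dk}$ summands, so (8) again gives (9).

Finally, $\binom nk(Aw^2)^k\le(L/4)^k/k!\le4^{-k}\binom{L+k-1}k$. Combined with (9), this proves the lemma. ∎

### 5.3 Two ensembles

Put $R=d^4$. Let $m\in[d,d^2]$ be a real parameter, chosen below, and put $p=m/R$.

Let $\varphi_0,\dots,\varphi_{4D}$ be the polynomials of degree at most $4D$ with $\int_0^1t^k\varphi_j(t)\,dt=\delta_{jk}$ for $0\le k\le4D$. Fix $\gamma\in(0,1]$ such that $\gamma\sum_j\sup_{[0,1]}|\varphi_j|\le1$. It depends only on $D$. Set
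$$\eta=\sqrt{\gamma p},\qquad f=1-\sum_{k=2,4,\dots,4D}\frac{(1-p)\eta^k}p\,\varphi_k .$$
The coefficients in this sum lie in $[0,\gamma]$, so $f$ is a probability density on $[0,1]$.

A *label* is a random pair $(b,s)$, with *weight* $\xi=b+\eta s$. We use two distributions.

- **Type 0.** With probability $p$, $b$ is uniform on $[0,1]$ and $s=0$. Otherwise $b=s=0$.
- **Type 1.** With probability $p$, $b$ has density $f$ and $s=0$. Otherwise $b=0$ and $s$ is a uniform sign.

In both cases $|\xi|\le1$. By construction,
$$\mathbb E_0\xi^k=\mathbb E_1\xi^k\quad(k\le4D),\qquad|\mathbb E_0\xi^k-\mathbb E_1\xi^k|\le2p\quad(k>4D).\tag{10}$$

Take copies $X_1,\dots,X_R$ of $X$ and labels $(b_i,s_i)$, all independent. With $a=1/(3D)$, define
$$\tau=\pi+\frac am\sum_ib_iX_i,\qquad W=\frac1{\sqrt R}\sum_is_iX_i .$$

**Lemma 10.** There is $C_1=C_1(D)\ge1$ with the following property. Suppose each label is of type 0, of type 1, or identically zero. Then, with probability at least $1-Ce^{-N}$,
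$$\tau\text{ is a separable state},\qquad\|W\|\le\frac{C_1}{\sqrt d},\qquad\|W\|_\times\le\beta:=\frac{C_1\sqrt N}d .\tag{11}$$
If all labels are of type 1, then also $\|W\|_2^2\ge\frac12$ with probability $1-o(1)$.

*Proof.* We have $\operatorname{tr}\tau=1$. By (7),
$$\tau=\frac am\sum_ib_i\big(P_i+(D-1)\pi\big)+\sum_c\Big(\frac\pi D-\frac am\sum_ib_iP_i^{[c]}\Big).$$
The $c$-th term of the last sum is a product operator. It is positive if $\|\sum_ib_iP_i^c\|\le3m/L$. By (F4), this fails with probability at most $Le^{-m/L}\le e^{-N}$. This gives separability.

For unit vectors $u,u'\in\mathcal G$, orthogonality of the terms of $P$ gives
$$\mathbb E|\langle u,Xu'\rangle|^2\le\mathbb E|\langle u,Pu'\rangle|^2\le\|\mathbb EP^{\otimes2}\|=\binom{L+1}2^{-D}\le\frac C{d^2}.$$
So $\langle u,Wu'\rangle$ is a sum of independent centred terms, each bounded by $d^{-2}$, with total variance at most $C/d^2$. Bernstein's inequality gives
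$$\mathbb P\big(|\langle u,Wu'\rangle|>C\sqrt t/d\big)\le4e^{-t}\qquad(0<t\le d^2).$$

For $\|W\|$, take $u,u'$ in a $\frac14$-net of the unit sphere of $\mathcal G$. There are at most $9^{4d}$ pairs, and we choose $t=10d$. For $\|W\|_\times$, take each of the $2D$ factors in a $\frac1{4D}$-net of the unit sphere of $\mathbb C^L$. There are at most $e^{CN}$ choices, and we choose $t$ to be a large multiple of $N$. In each case the supremum is at most twice the maximum over the net. A union bound proves (11).

Finally, suppose all labels are of type 1. In the expansion of $\|W\|_2^2$, the diagonal part $R^{-1}\sum_is_i^2\|X_i\|_2^2$ is at most $1$ and has mean $1-o(1)$. The off-diagonal part has mean zero and variance at most $2/R$. ∎

We now choose the parameters:
$$\kappa=48C_1\max\Big\{\frac\varepsilon{\sqrt d},\frac{\sqrt N}d\Big\},\qquad m=\frac{a^2\gamma}{\kappa^2},\qquad\delta=\frac{24C_1\varepsilon}{\kappa\sqrt d},\qquad w=\frac{\delta a}m .$$
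Then $\delta\le\frac12$ and $\kappa\ge48\beta$. With $c_2=a^2\gamma/(48C_1)^2\le1$,
$$m=c_2\min\Big\{\frac d{\varepsilon^2},\frac{d^2}N\Big\},\qquad w^2=\frac{(24C_1)^2\varepsilon^2}{\gamma\,d\,m}.\tag{12}$$
Put $\varepsilon_0=\min\{\sqrt{c_2},\,1/(288C_1^2)\}$. For $\varepsilon\le\varepsilon_0$ and large $N$, we have $d\le m\le d^2$ and $w\le1/(12d)$.

Our random matrix, of trace one, is
$$\varrho=(1-\delta)\Omega+\delta\,\iota(\pi)+w\sum_{i=1}^R\xi_i\,\iota(X_i)=(1-\delta)\Omega+\delta\,\iota(\tau+\kappa W).$$
It has three properties.

**(a) It is well conditioned.** On the event (11),
$$\varrho\ge\Big(\frac1{3d}-\frac{24C_1^2\varepsilon}d\Big)I\ge\frac I{4d}.$$

**(b) If all labels are of type 0, it is separable** with probability $1-o(1)$. Indeed, $W=0$ in this case.

**(c) If all labels are of type 1, it is $\varepsilon$-far from $\mathrm{Sep}$** with probability $1-o(1)$. To see this, assume (11) and $\|W\|_2^2\ge\frac12$, and form $\mathcal W$ as in Lemma 8. Since $\tau$ is separable, $|\operatorname{tr}W\tau|\le\beta$. Using $\operatorname{tr}W=0$, we get
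$$\operatorname{tr}\mathcal W\varrho=\delta\big(2\beta-\operatorname{tr}W\tau-\kappa\|W\|_2^2\big)\le\delta\Big(3\beta-\frac\kappa2\Big)\le-\frac{\delta\kappa}4 .$$
Also $\|\mathcal W\|\le3C_1/\sqrt d$. Hence every $\sigma\in\mathrm{Sep}$ satisfies
$$\|\varrho-\sigma\|_1\ge\frac{\delta\kappa\sqrt d}{12C_1}=2\varepsilon .$$

### 5.4 The ensembles cannot be distinguished

Assume that
$$Anw^2\le L/4.\tag{13}$$
Let $\tilde\varrho=\varrho$ if $\varrho\ge0$, and $\tilde\varrho=I/d$ otherwise. For $0\le j\le R$, let $\mathcal E_j=\mathbb E\,\mathcal D(\tilde\varrho)$ when the first $j$ labels are of type 1 and the others are of type 0.

To compare $\mathcal E_{j-1}$ with $\mathcal E_j$, condition on all $X_i$ and all labels with $i\ne j$. Let $\rho_0$ be the value of $\varrho$ when the $j$-th label is set to zero. By Lemma 10 and (a), $\rho_0\ge I/(4d)$ except with probability $Ce^{-N}$.

When $\rho_0\ge I/(4d)$, the matrix $\varrho=\rho_0+w\xi_j\,\iota(X_j)$ is positive for every $\xi_j$ and $X_j$, because $w\le1/(12d)$. The two conditional expectations then differ by
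$$\sum_kw^k\big(\mathbb E_1\xi^k-\mathbb E_0\xi^k\big)F_k .$$
By (10) and Lemma 9, this has norm at most
$$2p\sum_{k>4D}2^{-k}\binom{L+k-1}k^{-1/2}\le2p\binom{L+4D}{4D+1}^{-1/2}\le Cp\,N^{-2D-1/2}.$$

Sum over $j$. Since $R=N^{4D}$ and $Rp=m\le N^{2D}$,
$$\|\mathcal E_R-\mathcal E_0\|_1\le CN^{4D}e^{-N}+CN^{-1/2}=o(1).$$
By (b), a test would accept $\mathcal E_0$ with probability at least $\frac23-o(1)$. By (c), it would accept $\mathcal E_R$ with probability at most $\frac13+o(1)$. For large $N$ this is a contradiction.

So every test violates (13). By (12),
$$n>\frac L{4Aw^2}\ge c\,\frac dA\cdot\frac{Nm}{\varepsilon^2}=c\,c_2\,\frac dA\,Q(N,\varepsilon).$$
Taking $A=4d$ gives the lower bound in Theorem 1. Taking $A=2^{D+2}$ gives the lower bound in Theorem 2. ∎
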